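# Extreme values of $S(t)$ without the Riemann hypothesis, and the threshold in Karatsuba's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that
$$S(t)=\Omega_\pm\Big(\sqrt{\log t\,\log\log\log t/\log\log t}\,\Big).$$
The best previous unconditional result, due to Tsang (1986), is $\Omega_\pm((\log t/\log\log t)^{1/3})$. Our bound was known only under the Riemann hypothesis. The main new tool is a mean value theorem which shows that zeros far from the critical line are rare with respect to every sparse resonator.

We also answer two questions of Korolev on very short intervals, under the Riemann hypothesis, and show unconditionally that the threshold $\pi^{-1}\log\log\log T$ in Karatsuba's problem cannot be lowered.

## 1. Introduction

Write $\log_k$ for the $k$-fold logarithm, RH for the Riemann hypothesis, and $\rho=\beta+i\gamma$ for the nontrivial zeros of $\zeta$. Put
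$$S_0(t)=S(t)=\frac1\pi\arg\zeta(\tfrac12+it),\qquad S_1(t)=\int_0^tS(u)\,du .$$

Selberg's convolution formula expresses local averages of $\log\zeta$ as a sum over primes plus a sum over zeros off the critical line. Korolev [11, 12] used it to find extreme values in very short intervals, assuming RH so that the second sum vanishes. This raises two questions: how much of the method survives without RH, and how short can the intervals be?

### 1.1. The main theorem

Selberg [14] proved $S(t)=\Omega_\pm((\log t)^{1/3}(\log_2t)^{-7/3})$. Tsang [17] improved this to
$$S(t)=\Omega_\pm\big((\log t/\log_2t)^{1/3}\big),$$
which has remained the unconditional record (see [7, 19]).

On RH, Montgomery [13] obtained $\Omega_\pm((\log t/\log_2t)^{1/2})$. Still on RH, Bondarenko and Seip [5] gained a factor $(\log_3t)^{1/2}$, and Chirre and Mahatab [6] obtained this gain for both signs.

For $S_1$, Tsang [17, 18] proved unconditionally $\Omega_+((\log t)^{1/2}(\log_2t)^{-3/2})$ and $\Omega_-((\log t)^{1/3}(\log_2t)^{-4/3})$. The best results for $S_1$ on RH are in [5, 19].

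We reach the best conditional orders of magnitude with no hypothesis.

**Theorem 1.** *Fix $\frac12<\vartheta<1$. There is $c>0$ such that for all large $T$, for $j\in\{0,1\}$, and for either sign,*

$$\text{(a)}\qquad \sup_{T^\vartheta\le t\le T}\pm S_j(t)\ \ge\ \frac{c}{(\log_2T)^j}\sqrt{\frac{\log T\,\log_3T}{\log_2T}},$$

$$\text{(b)}\qquad \sup_{T\le t\le T+T^\vartheta}\pm S_j(t)\ \ge\ \frac{c}{(\log_2T)^j}\sqrt{\frac{\log T}{\log_2T}}.$$

Farmer, Gonek and Hughes [8] conjecture that the maximal order of $S(t)$ is $\sqrt{\log t\log_2t}$. So the exponent $\frac12$ is expected to be optimal.

The old exponent $\frac13$ arises as follows (see Dobner [7]; we ignore powers of $\log_2T$). Zeros at distance $v$ from the critical line can change a local average of $S$ by $v^2\log T$. Zero density estimates allow such zeros near a proportion $T^{-cv}$ of all $t$. The prime sum has size $V$ on a proportion about $e^{-V^2}$. Comparing these two sets requires $V^2<v\log T$ and $v^2\log T<V$, and hence $V^3<\log T$.

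We instead bound the exceptional set with respect to the resonator itself. To state the tool, let $\hat f(t)=\int f(x)e^{-itx}dx$ and let $\|\cdot\|$ be the norm of $L^2(\mathbb R)$. Call $f\in L^2(\mathbb R)$ **$(N,H)$-sparse** if it vanishes outside a union of at most $N$ closed intervals of length $1/H$. For $f\ne0$ define the probability measure
$$d\nu_f(t)=\frac{|\hat f(t)|^2}{2\pi\|f\|^2}\,dt .$$

**Theorem 2.** *Fix $0<\varepsilon\le\frac1{400}$ and let $H$ be large. If $f\neq0$ is $(H^\varepsilon,H)$-sparse, $X\le H^{1-2\varepsilon}$ and $|a_n|\le1$, then*
$$\bigg(\int\Big|\sum_{n\le X}\frac{a_n}{n^{1/2+it}}\Big|^2d\nu_f(t)\bigg)^{1/2}\le\exp\big((\log H)^{1/2+40\varepsilon}\big).$$

The intervals may be placed anywhere. This matters because the Bondarenko–Seip resonator involves integers larger than any fixed power of $T$, so twisted moment formulas do not apply to it.

### 1.2. Very short intervals

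Let $F(T;H)=\max_{|t-T|\le H}|\zeta(\frac12+it)|$. Balasubramanian [2] proved
$$F(T;H)\ge\exp\big(c\sqrt{\log H/\log_2H}\,\big)\tag{1}$$
for $\log_2T\ll H\le T/10$. Karatsuba [10] asked for a proof that $F(T;H)\ge1$ when $H\ge\log_3T$.

On RH, Korolev [11] proved $F(T;H)\ge A$ for $H\ge\pi^{-1}\log_3T+c_0(A)$. In [12] he asked how small $H$ can be if $F(T;H)$ is to exceed $\exp((\log H)^{1/2-\varepsilon})$, and how small if it is to tend to infinity. On RH he reached $H=(\log_3T)^{2+\varepsilon}$ and $H=(\log_3T)^{1+\varepsilon}$ respectively. The two questions turn out to have the same answer.

**Theorem 3.** *(a) Assume RH and fix $\varepsilon>0$. Then (1) holds, with some $c>0$, for all large $T$ and $(\frac1\pi+\varepsilon)\log_3T\le H\le T/2$.*

*(b) Unconditionally, there are absolute constants $c,C>0$ with the following property. If $T$ is large and $1\le H\le\frac1\pi(\log_3T-\log_4T)-C$, then some interval $[t-H,t+H]\subset[T,2T]$ satisfies*
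$$F(t;H)\le\exp\big(-(\log T)^{c\,e^{-\pi H}}\big).$$

Thus, on RH, the longest subinterval of $[T,2T]$ on which $|\zeta(\frac12+it)|\le1$ has length $(\frac2\pi+o(1))\log_3T$. Theorem 3(a) is the only result here whose proof uses RH.

The resonators of §4 are versions of those of Soundararajan [15] and of Bondarenko and Seip [4, 5], who built on Aistleitner [1]. The kernel of §5 is Montgomery's [13]. The duality step in §7 is in the spirit of the work of Voronin and Bagchi on universality.

## 2. Proof of Theorem 2

Put $U_nf(x)=f(x-\log n)$. By Plancherel's theorem,
$$\int n^{-it}d\nu_f=\frac{\langle U_nf,f\rangle}{\|f\|^2},\qquad \int\Big|\sum c_nn^{-it}\Big|^2d\nu_f=\frac{\|\sum c_nU_nf\|^2}{\|f\|^2}.\tag{2}$$

We first treat sums over primes.

**Lemma 4.** *Let $\mathcal P$ be a set of primes not exceeding $P$, and let $k\ge1$ be an integer with $P^{2k}\le H$. If $M\ge1$ and $g$ is $(M,H)$-sparse, then*
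$$\Big\|\sum_{p\in\mathcal P}U_pg\Big\|\le\big(2\sqrt{3k|\mathcal P|}+4kM^{1/k}\big)\|g\|.$$

*Proof.* Let $E$ be the union of intervals supporting $g$. Form a bipartite graph on two copies of $\mathbb R$. Its edges are the pairs $(x,p)\in E\times\mathcal P$, and $(x,p)$ joins the left vertex $x$ to the right vertex $x+\log p$. The edges at any vertex carry distinct primes, so all degrees are at most $|\mathcal P|$.

For a Borel set $\Gamma$ of edges put
$$g_\Gamma(z)=\sum_{p:\ (z-\log p,\,p)\in\Gamma}g(z-\log p).$$
If $\Gamma$ has left degrees at most $d_1$ and right degrees at most $d_2$, then Cauchy–Schwarz gives
$$\|g_\Gamma\|^2\le d_1d_2\|g\|^2.\tag{3}$$

*Claim.* Suppose $d_1,d_2>2k$ and $(d_1-2k)(d_2-2k)>k^2M^{1/k}$. Then every Borel set of edges splits into two Borel sets, the first with left degrees at most $d_1$ and the second with right degrees at most $d_2$.

We use the usual peeling argument. Alternate the following two operations indefinitely:

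- move to the first set all remaining edges at left vertices of current degree at most $d_1$;
- move to the second set all remaining edges at right vertices of current degree at most $d_2$.

A vertex treated in this way has no edges afterwards, so the two sets satisfy the required degree bounds. It remains to show that every edge is moved.

Suppose not. Degrees are finite, so they stabilize. Hence, in the graph formed by the edges never moved, all left degrees exceed $d_1$ and all right degrees exceed $d_2$.

Start at a left vertex $x$ of this graph, and count walks of length $2k$ whose primes $p_1,q_1,\dots,p_k,q_k$ are all distinct. There are at least
$$(d_1-2k)^k(d_2-2k)^k>k!^2M$$
such walks. Each ends at the point
$$x+\log\frac{p_1\cdots p_k}{q_1\cdots q_k}\in E.$$
By unique factorization, at most $k!^2$ walks share an endpoint. So there are more than $M$ endpoints.

Two distinct endpoints differ by $\log(u/v)$ for integers $v<u\le P^{2k}\le H$, and $\log(u/v)>1/u\ge1/H$. Each of the intervals forming $E$ therefore contains at most one endpoint. This contradiction proves the claim.

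Now let $d=4kM^{1/k}$. Apply the claim to the set of all edges with $(d_1,d_2)=(d,3k)$. Apply it again to the first of the resulting sets with $(d_1,d_2)=(3k,d)$. This partitions the edges into three sets, whose left and right degrees are bounded by
$$(|\mathcal P|,3k),\qquad(3k,|\mathcal P|),\qquad(d,d).$$
The lemma follows from (3). ∎

*Proof of Theorem 2.* By (2) and the pointwise triangle inequality, we may assume $f\ge0$, $\|f\|=1$ and $a_n=1$. Put
$$\ell=\log H,\qquad N=H^\varepsilon,\qquad Y=N^4,\qquad M=NY^2=H^{9\varepsilon}.$$

**Step 1: integers up to $Y$.** For $j\ge1$ with $2^j\le Y^2$, let
$$A_j=\sum_{2^{j-1}<p\le2^j}p^{-1/2}U_p .$$
Take $P=2^j$ and $k=\lfloor\ell/(2j\log2)\rfloor$ in Lemma 4. Then $k\ge\ell/(4j\log2)$, so $M^{1/k}\le2^{36\varepsilon j}$.

The trivial bound, Lemma 4 and Chebyshev's estimate give $\|A_jg\|\le B_j\|g\|$ for every nonnegative $(M,H)$-sparse $g$, where
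$$B_j\ll\min\Big(2^{j/2},\ \frac{\ell^{1/2}}j+\ell\,2^{-(1/2-36\varepsilon)j}\Big).$$
Use the first bound when $2^j\le\ell$ and the second otherwise. This gives $\sum_jB_j\ll_\varepsilon\ell^{1/2+36\varepsilon}$.

If a squarefree $m\le Y$ has $k_j$ prime factors in $(2^{j-1},2^j]$, then $\prod_j2^{jk_j}\le m^2\le Y^2$. Hence, pointwise,
$$\sum_{m\le Y}\frac{\mu^2(m)}{\sqrt m}U_mf\ \le\sum_{(k_j):\ \prod2^{jk_j}\le Y^2}\ \Big(\prod_j\frac{A_j^{k_j}}{k_j!}\Big)f .$$
In each product, apply the operators one at a time. Every intermediate function is a nonnegative combination of the $U_nf$ with $n\le Y^2$, so it is $(M,H)$-sparse. The right side therefore has norm at most $\exp(\sum_jB_j)$. Writing $n=d^2m$ with $m$ squarefree, we obtain
$$\Big\|\sum_{n\le Y}n^{-1/2}U_nf\Big\|\le(1+\ell)\exp\big(O_\varepsilon(\ell^{1/2+36\varepsilon})\big).\tag{4}$$

**Step 2: integers up to $X$.** Expanding the square and extracting greatest common divisors gives
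$$\Big\|\sum_{n\le X}n^{-1/2}U_nf\Big\|^2\le(1+\ell)\sum_{\substack{a,b\le X\\(a,b)=1}}\frac{\langle U_af,U_bf\rangle}{\sqrt{ab}} .$$
Each inner product lies in $[0,1]$. The terms with $ab\le Y$ sum to at most the square of the left side of (4).

Consider the terms with $Z<ab\le2Z$, where $Z=2^iY<X^2$ and $i\ge0$. Such a term vanishes unless $\log(a/b)$ lies in the difference set of the support of $f$. That set is covered by at most $N^2$ intervals of length $2/H$.

For distinct coprime pairs $(a,b)$ and $(a',b')$ in this range, the integers $ab'$ and $a'b$ are distinct, and the smaller is at most $2Z$. So the numbers $\log(a/b)$ are at least $1/(4Z)$ apart. The terms with $ab>Y$ therefore sum to at most
$$\sum_Z\frac{N^2(1+8Z/H)}{\sqrt Z}\ll\frac{N^2}{\sqrt Y}+\frac{N^2X}H\ll1 .$$
Together with (4), this proves the theorem. ∎

## 3. Zeros are rare with respect to a sparse resonator

Fix $0<\varepsilon\le\frac1{400}$. Let $T$ be large and put $L=\log T$. Call $t$ **bad** if $\zeta$ has a zero with
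$$\beta\ge\tfrac12+L^{-1/2+50\varepsilon},\qquad|\gamma-t|\le L^2 .$$

**Proposition 5.** *Suppose $H\le T$ and $H^{1-2\varepsilon}\ge T^{1/2}$, and let $f\ne0$ be $(H^\varepsilon,H)$-sparse. Then*
$$\nu_f\{t\text{ bad}:\ T^{1/2}\le|t|\le2T\}\le e^{-\sqrt L}.$$

*Proof.* Put $X=T^{1/2}$ and $W=L^{1/2+40\varepsilon}$. For $|a_n|\le1$ let
$$D(t)=\sum_{n\le X}\frac{a_n}{n^{1/2+it}},\qquad D^*(t)=\max_{m\le X}\ \max_{|u|\le2L^2}\Big|\sum_{n\le m}\frac{a_n}{n^{1/2+i(t+u)}}\Big| .$$

We first bound $D^*$ in mean square. For an integer $1\le m\le X$, let $w_m$ equal $1$ on $[0,\log m]$, vanish outside $(-1,\log(m+1))$, and interpolate linearly in between. Then
$$\hat w_m(\xi)\ll\min(L,|\xi|^{-1},X\xi^{-2}),$$
and Fourier inversion gives
$$\sum_{n\le m}\frac{a_n}{n^{1/2+i(t+u)}}=\frac1{2\pi}\int\hat w_m(u-\xi)D(t+\xi)\,d\xi .$$
Hence $D^*(t)\le\int w^*(\xi)|D(t+\xi)|\,d\xi$, where $w^*(\xi)=\max_{m,u}|\hat w_m(u-\xi)|$ has integral $O(L^3)$.

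Apply Theorem 2 to the coefficients $a_nn^{-i\xi}$. By Minkowski's inequality, $\|D^*\|_{L^2(\nu_f)}\ll L^3e^W$. So, outside a set of $\nu_f$-measure $O(L^6e^{-2W})$, we have $D^*(t)\le e^{2W}$ both for $a_n=1$ and for $a_n=\mu(n)$.

It suffices to show that no such $t$ with $T^{1/2}\le|t|\le2T$ is bad. Let $\mathcal M(s)=\sum_{n\le X}\mu(n)n^{-s}$. The approximate functional equation gives
$$|\zeta(\tfrac12+i\tau)|\le2\Big|\sum_{n\le\sqrt{|\tau|/2\pi}}n^{-1/2-i\tau}\Big|+O(1).$$
Therefore $(\zeta\mathcal M)(\frac12+i\tau)\ll e^{4W}$ for $|\tau-t|\le2L^2$.

Suppose a zero $\rho$ makes $t$ bad. On the rectangle $\frac12\le\Re s\le2$, $|\Im s-\gamma|\le L$, consider the holomorphic function
$$g(s)=(\zeta(s)\mathcal M(s)-1)\,X^{(s-\rho)/2}e^{(s-\rho)^2}.$$
We have $|g(\rho)|=1$. On the boundary:

- On the left side, $g\ll\exp(4W-\frac14L^{1/2+50\varepsilon})$.
- On the right side, $\zeta\mathcal M-1\ll1/X$, so $g\ll X^{-1/4}$.
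- On the horizontal sides, $g\ll T^{O(1)}e^{-L^2}$.

All three bounds tend to $0$, which contradicts the maximum principle. ∎

## 4. Resonators

In this section $L$ is any large number, $\lambda=\log L$, and $\mathcal P$ is the set of primes in $(L,L^{5/4}]$. A **weight** is a function $r\ge0$, supported on squarefree products of primes in $\mathcal P$, with $\sum r(m)^2=1$. Its **gain** is
$$G(r)=\sum_{p\in\mathcal P}\frac1{\sqrt p}\sum_mr(m)r(mp).$$

**Lemma 6.** *Fix $\kappa>0$ and let $N=e^{\kappa L}$. For large $L$:*

*(a) some weight supported on at most $N$ integers has $G(r)\gg_\kappa\sqrt{L\log\lambda/\lambda}$;*

*(b) some weight supported in $[1,N]$ has $G(r)\gg_\kappa\sqrt{L/\lambda}$.*

*Proof.* Form a random integer $\mathbf m$ by including each $p\in\mathcal P$ as a factor independently, with probability $\theta_p$. Let $q(m)=\mathbb P(\mathbf m=m)$. We choose $\theta_p$ and a cost function $c(m)$ as follows, with $\delta>0$ a small constant.

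(a) Let $J=\lfloor\sqrt\lambda\rfloor$. For $1\le j\le J$, put $\theta_p=\delta/(2^jj^2\log J)$ on the primes in $(2^jL\lambda,2^{j+1}L\lambda]$. There are $\asymp2^jL$ such primes, all in $\mathcal P$. Put $\theta_p=0$ elsewhere, and $c(m)=\log(1/q(m))$. For $L$ large in terms of $\delta$,
$$\mathbb E\,c(\mathbf m)\le\sum_p\theta_p\log\frac e{\theta_p}\ll\frac{\delta L}{\log J}\sum_{j\le J}\frac{j+\log(\delta^{-1}\log J)}{j^2}\ll\delta L,$$
$$\sum_p\sqrt{\frac{\theta_p}p}\asymp\sqrt{\frac{\delta L}{\lambda\log J}}\ \sum_{j\le J}\frac1j\asymp\sqrt{\frac{\delta L\log\lambda}\lambda}.$$

(b) Put $\theta_p=\delta L/(p\lambda)$ and $c(m)=\log m$. By Mertens' estimates, $\mathbb E\,c(\mathbf m)\ll\delta L$ and $\sum_p\sqrt{\theta_p/p}\asymp\sqrt{\delta L/\lambda}$.

In both cases fix $\delta$ so that $\mathbb E\,c(\mathbf m)\le\kappa L/8$ and $\theta_p\le\frac14$. Let $r(m)=\sqrt{q(m)}$ if $c(m)\le\kappa L$, and $r(m)=0$ otherwise. The support is as required. (In case (a), each $m$ in the support has $q(m)\ge1/N$.)

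If $\theta_p>0$, $q(m)>0$ and $p\nmid m$, then $q(mp)\ge\theta_pq(m)$ and $c(mp)\le c(m)+O(\lambda)$. Markov's inequality therefore gives
$$\sum_mr(m)r(mp)\ge\sqrt{\theta_p}\ \mathbb P\big(p\nmid\mathbf m,\ c(\mathbf m)\le\tfrac12\kappa L\big)\ge\tfrac12\sqrt{\theta_p}.$$
Since $\sum r(m)^2\le1$, normalizing $r$ only increases the gain. ∎

We now turn weights into $(N,H)$-sparse functions of norm $1$. Let $H>N^2$ and $I_m=[\log m,\log m+1/H]$.

**The long resonator.** For $r$ as in (a), let
$$f=\Big(H\sum_mr(m)^2\mathbf 1_{I_m}\Big)^{1/2}.$$
Cauchy–Schwarz gives $f\cdot U_pf\ge H\sum_mr(m)r(mp)\mathbf 1_{I_{mp}}$ pointwise. So for every prime $p$,
$$\int p^{-it}d\nu_f\ge\sum_mr(m)r(mp).\tag{5}$$
By Cauchy–Schwarz again, $|\hat f|^2\le N/H$. Also $f$ is a step function with at most $2N$ jumps, each of size at most $\sqrt H$, so $|\hat f(t)|\le2N\sqrt H/|t|$. These two bounds give
$$\nu_f\{H/N^2\le|t|\le HN^3\}=1-O(1/N).\tag{6}$$

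**The short resonator centred at $t_0$.** For $r$ as in (b), let
$$f=\sum_mr(m)U_mf_0,\qquad f_0(x)=\sqrt H\,e^{it_0x}\mathbf 1_{[0,1/H]}(x).$$
The intervals $I_n$ with $n\le N^2$ are disjoint, so
$$\int n^{-it}d\nu_f=\sum_mr(m)r(mn)\qquad(n\le N).\tag{7}$$
Since $|\hat f(t)|\le2\sqrt{NH}/|t-t_0|$, we also have
$$\nu_f\{|t-t_0|\le HN^3\}=1-O(1/N).\tag{8}$$

## 5. Proof of Theorem 1

### 5.1. Standard tools

We use the following facts from [16, Chapter IX]. Uniformly for $\frac12\le\sigma\le2$, each of
$$\#\{\rho:|\gamma-t|\le1\},\qquad S(t),\qquad S_1(t),\qquad\int_t^{t+1}|\log\zeta(\sigma+iu)|\,du$$
is $O(\log(|t|+2))$. Moreover,
$$\pi S_1(t)=\int_{1/2}^2\log|\zeta(\sigma+it)|\,d\sigma+O(1).\tag{9}$$

We also use Selberg's convolution formula ([14]; see [17, Lemma 5] and [12, Lemma 1]). Let $K(z)$ be holomorphic and $O((1+|z|)^{-2})$ in a strip $|\Im z|\le b$ with $b>\frac12$. Then for $\frac12\le\sigma\le2$,
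$$\begin{aligned}\int\log\zeta(\sigma+i(t+u))K(u)\,du={}&\sum_{n\ge2}\frac{\Lambda(n)\hat K(\log n)}{n^{\sigma+it}\log n}+2\pi\sum_{\beta>\sigma}\int_0^{\beta-\sigma}K(\gamma-t-iv)\,dv\\&-2\pi\int_0^{\max(0,1-\sigma)}K(-t-iv)\,dv .\end{aligned}\tag{10}$$

With $\lambda=\log L$ and $\phi\in\mathbb R$, take
$$\Phi(u)=\frac\lambda{4\pi}\Big(\frac{\sin(\lambda u/4)}{\lambda u/4}\Big)^2,\qquad K(u)=\Phi(u)\big(1+\cos(\lambda u+\phi)\big).$$
Then $\hat\Phi(\xi)=\max(0,1-2|\xi|/\lambda)$ and
$$\hat K(\xi)=\hat\Phi(\xi)+\tfrac12e^{i\phi}\hat\Phi(\xi-\lambda)+\tfrac12e^{-i\phi}\hat\Phi(\xi+\lambda).\tag{11}$$
On the real line $K\ge0$, and $\int K=1$. For complex arguments,
$$|K(x+iy)|+|K'(x+iy)|\ll\frac{\lambda^2L^{3|y|/2}}{1+x^2}.\tag{12}$$

### 5.2. Points that are not bad

Now let $L=\log T$, and put
$$Q_j(t)=\sum_p\frac{\hat\Phi(\log p-\lambda)}{p^{1/2+it}(\log p)^j}.$$
Only primes $p\le L^{3/2}$ occur, so $Q_j(t)\ll L$.

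**Lemma 7.** *If $T^{1/2}\le t\le2T$ and $t$ is not bad, then for $j\in\{0,1\}$, uniformly in $\phi$,*
$$\pi\int_{|u|\le L^2}S_j(t+u)K(u)\,du=\tfrac12\Im\big(i^je^{i\phi}Q_j(t)\big)+O(\lambda^2L^{1/4}).$$

*Proof.* Extending the integral to $\mathbb R$ costs $O(1)$.

For $j=0$, take imaginary parts in (10) with $\sigma=\frac12$. Since $K$ is real on $\mathbb R$,
$$|\Im K(x-iv)|\le v\max_{0\le y\le v}|K'(x-iy)|.$$
For $j=1$, take real parts in (10), integrate over $\frac12\le\sigma\le2$, and use (9).

In both cases, by (12), the zeros contribute
$$\ll\lambda^2\sum_{\beta>1/2}\frac{(\beta-\frac12)^2L^{3(\beta-1/2)/2}}{1+(\gamma-t)^2}.$$
Since $t$ is not bad and $\varepsilon\le\frac1{400}$, the zeros with $|\gamma-t|\le L^2$ have $\beta-\frac12\le L^{-3/8}$. They contribute $O(\lambda^2L^{-3/4}\cdot L)$. The remaining zeros contribute $O(\lambda^2L^{3/4}\cdot L^{-1})$. The last term of (10) is $O(1)$.

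In the sum over $n$, insert (11). Its first term contributes $\ll\sum_{n\le L^{1/2}}n^{-1/2}\ll L^{1/4}$, and its third term vanishes at $\xi=\log n$. In the second term, proper prime powers contribute $O(\lambda)$ and primes give the main term. For $j=1$ we have used $\int_{1/2}^2n^{-\sigma}d\sigma=(n^{-1/2}-n^{-2})/\log n$, where the terms $n^{-2}$ contribute $O(1)$. ∎

### 5.3. Conclusion

Fix $\eta\in(\vartheta,1)$ for part (a), and $\eta\in(\frac12,\vartheta)$ for part (b). Put $H=T^\eta$ and $N=H^\varepsilon$.

For (a), let $f$ be the long resonator and $\mathcal T$ the set in (6). For (b), let $f$ be the short resonator centred at $T+\frac12T^\vartheta$ and $\mathcal T$ the set in (8).

Fix $\varepsilon$ small enough that $H^{1-2\varepsilon}\ge T^{1/2}$ and that, for every $t\in\mathcal T$, the interval $[|t|-L^2,|t|+L^2]$ lies in the range stated in the theorem.

We have $\hat\Phi(\log p-\lambda)\ge\frac12$ for $p\in\mathcal P$. So (5) or (7) gives
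$$\int Q_j\,d\nu_f\gg\lambda^{-j}G(r).$$
By Proposition 5 and (6) or (8), the points that are bad or lie outside $\mathcal T$ have $\nu_f$-measure $O(e^{-\sqrt L})$. They contribute $o(1)$ to this integral.

Hence some $t\in\mathcal T$ is not bad and satisfies $|Q_j(t)|\gg\lambda^{-j}G(r)$. Both properties are invariant under $t\mapsto-t$, so we may take $t>0$.

Given the sign, choose $\phi$ so that $\pm\Im(i^je^{i\phi}Q_j(t))=|Q_j(t)|$. Since $G(r)\gg\sqrt{L/\lambda}$, the error term in Lemma 7 is negligible. As $K\ge0$ and $\int K=1$, we conclude that
$$\sup_{|u|\le L^2}\pm S_j(t+u)\gg\lambda^{-j}G(r).$$
The bounds of Lemma 6 now give both parts of Theorem 1. ∎

## 6. Proof of Theorem 3(a)

In this section $L=\log H$, $\lambda=\log L$, and $K$ is the kernel of §5.1 with $\phi=0$. Fix $0<a<\pi$ with $a(\frac1\pi+\varepsilon)>1$, and fix $b$ with $\frac12<b<\min(1,\frac\pi{2a})$. Following [11], we use a double exponential cutoff:
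$$\Theta(u)=e^{1-\cosh au},\qquad K^*=K\Theta .$$

We need two estimates for $\widehat{K^*}$. First, $\Theta$ is bounded in $|\Im u|\le b$. Shifting the contour and using (12) gives $\widehat{K^*}(\xi)\ll L^2e^{-b|\xi|}$. In particular,
$$P(t):=\sum_{n\ge2}\frac{\Lambda(n)\widehat{K^*}(\log n)}{n^{1/2+it}\log n}\ll L^2 .$$
Second, $\Theta$ is a Schwartz function with $\Theta(0)=1$, and $\hat K$ has Lipschitz constant $O(1/\lambda)$. Therefore
$$\widehat{K^*}=\frac1{2\pi}\hat K*\hat\Theta=\hat K+O(1/\lambda).$$
Since $K^*$ is real and even, $\widehat{K^*}$ is real, and $\widehat{K^*}(\log p)\ge\frac15$ for $p\in\mathcal P$.

Take the short resonator centred at $T$, with $H^{1/2}$ in place of $H$ and with $N=H^{1/100}$. By (7), the only prime powers $n\le N$ that contribute to $\int P\,d\nu_f$ are the primes of $\mathcal P$. So
$$\Re\int P\,d\nu_f\ge\tfrac15G(r)-O(L^2N^{1/2-b}).$$
By (8), some $t$ with $|t-T|\le H^{2/3}$ has $\Re P(t)\gg\sqrt{L/\lambda}$. On RH, (10) then gives
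$$\int\log|\zeta(\tfrac12+i(t+u))|\,K^*(u)\,du\gg\sqrt{L/\lambda}.$$

Let $H_1=H-H^{2/3}$. The range $|u|>H_1$ contributes
$$\ll\lambda\sum_{k\ge H_1-1}e^{-\cosh ak}\log(T+k)\ll1,$$
because $a(H_1-1)\ge(1+\varepsilon')\log_3T$ for some fixed $\varepsilon'>0$. Since $K^*\ge0$ and $\int K^*\le1$, we obtain $\log F(T;H)\gg\sqrt{L/\lambda}$. ∎

## 7. Proof of Theorem 3(b)

Put $L=\log T$, $y=\sqrt L$, $\Xi=\log y$ and $h=H+1$. Define
$$A=\min_\omega\sum_{p\le2y}\frac{|\hat\omega(\log p)|}{\sqrt p},$$
where $\omega$ runs over probability measures on $[-h,h]$. Trivially $A\ll L^{1/4}$.

The sum equals the maximum of $-\Re\int\sum_p b_pp^{-1/2-iu}\,d\omega(u)$ over complex numbers $|b_p|\le1$. By the minimax theorem, there are therefore $|b_p|\le1$ with
$$\Re\sum_{p\le2y}b_pp^{-1/2-iu}\le-A\qquad(|u|\le h).\tag{13}$$

**Step 1: $A$ is large.** Let $\omega$ attain the minimum. By Ingham's theorem [9], for large $x$ each of the intervals $(x-x^{2/3},x]$ and $(x,x+x^{2/3}]$ contains $\gg x^{2/3}/\log x$ primes.

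Choose one prime from each interval, and interpolate $\hat\omega$ linearly between their logarithms. Since $|\hat\omega''|\le h^2$, averaging over the choices gives
$$|\hat\omega(\log x)|\ll\frac{\log x}{x^{2/3}}\sum_{|p-x|\le x^{2/3}}|\hat\omega(\log p)|+h^2x^{-2/3}.$$
Integrate this against $x^{-1/2}dx$ up to $x=y$. Use $|\hat\omega(-\xi)|=|\hat\omega(\xi)|$ for negative $\xi$, and $|\hat\omega|\le1$ for bounded $\xi$ and for $|\xi|>\Xi$. We obtain
$$B:=1+\int|\hat\omega(\xi)|\,e^{|\xi|/2-\xi^2/\Xi}\,d\xi\ll\Xi A+h^2 .$$

Consider the entire function
$$\psi(z)=\frac1{2\pi}\int\hat\omega(\xi)e^{i\xi z-\xi^2/\Xi}d\xi=\sqrt{\frac\Xi{4\pi}}\int e^{-\Xi(z-u)^2/4}d\omega(u)$$
on the rectangle $|\Re z|\le h+1$, $|\Im z|\le\frac12$. The first expression gives $|\psi|\le B$ on the horizontal sides. The second gives $|\psi|\le\sqrt\Xi\,e^{-3\Xi/16}\le e^{-\Xi/8}$ on the vertical sides.

The real part of $\cosh\pi z$ vanishes on the horizontal sides and is at most $\cosh\pi(h+1)$ on the vertical sides. By the maximum principle,
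$$\Big|\psi(z)\exp\Big(\frac{\Xi\cosh\pi z}{8\cosh\pi(h+1)}\Big)\Big|\le B$$
throughout the rectangle.

On the real segment this gives $\psi\le B\exp(-\frac\Xi8e^{-\pi(h+1)})$. But the second expression for $\psi$ shows that its integral over this segment is at least $\frac12$. Put $c=e^{-2\pi}/48$ and $V=L^{ce^{-\pi H}}$. We have shown that
$$V^3=\exp\big(\tfrac\Xi8e^{-\pi(h+1)}\big)\ll h\,\Xi A+h^3 .$$
If $C$ is large, the hypothesis on $H$ gives $V\ge(\log L)^2$. Then $h\Xi$ and $h^3$ are $o(V)$, and so
$$A\ge V^2.\tag{14}$$

**Step 2: a small mean square.** Fix a smooth function $\Psi\ge0$ supported in $[1,2]$ and equal to $1$ on $[\frac54,\frac74]$. We use the twisted second moment: for coprime $m,n\le T^{1/100}$,
$$\int|\zeta(\tfrac12+i\tau)|^2\Big(\frac mn\Big)^{i\tau}\Psi\Big(\frac\tau T\Big)d\tau=\frac1{\sqrt{mn}}\int\Big(\log\frac\tau{2\pi mn}+2\gamma_0\Big)\Psi\Big(\frac\tau T\Big)d\tau+O(T^{1/2}).$$
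Here $\gamma_0$ is Euler's constant. This is a special case of [3, Theorem 1], obtained by polarization.

Let
$$\Pi(t)=\prod_{p\le2y}\big(1+\Re(b_pp^{it})\big)\ge0 .$$
Its expansion consists of terms $(m/n)^{it}$ with $m,n$ coprime and $mn\le T^{o(1)}$. The constant term is $1$, and the absolute values of the coefficients sum to $T^{o(1)}$.

For $|u|\le h$ put $\mathcal E(\sigma)=\prod_{p\le2y}(1+p^{-\sigma}\Re(b_pp^{-iu}))$. Summing the twisted moment over the expansion of $\Pi(\tau-u)$ gives
$$\int|\zeta(\tfrac12+i\tau)|^2\,\Pi(\tau-u)\Psi\Big(\frac\tau T\Big)d\tau=\int\Big[\Big(\log\frac\tau{2\pi}+2\gamma_0\Big)\mathcal E(\tfrac12)+\mathcal E'(\tfrac12)\Big]\Psi\Big(\frac\tau T\Big)d\tau+O(T^{2/3}).$$
By (13), $0<\mathcal E(\frac12)\le e^{-A}$. Also $(\mathcal E'/\mathcal E)(\frac12)\ll L$. Since $A\ll L^{1/4}$, the right side is $O(TLe^{-A})$.

Substitute $\tau=t+u$, restrict to $t\in[1.4T,1.6T]$, and integrate over $|u|\le h$. Termwise integration shows that $\int_{1.4T}^{1.6T}\Pi(t)\,dt=T/5+O(T^{o(1)})$. Hence some $t\in[1.4T,1.6T]$ satisfies
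$$\int_{-h}^h|\zeta(\tfrac12+i(t+u))|^2du\ll hLe^{-A}.\tag{15}$$

**Step 3: a pointwise bound.** Let $|u_0|\le H$. The function $u\mapsto\zeta(\frac12+i(t+u))$ is holomorphic and $O(T^2)$ on the disc $|u-u_0|\le1$. So on $I=[u_0-\frac12,u_0+\frac12]$ it differs by $O(1/T)$ from its Taylor polynomial of degree $n=\lceil5L\rceil$.

Every polynomial $R$ of degree at most $n$ satisfies $\max_I|R|\le(n+1)\|R\|_{L^2(I)}$, as one sees by expanding in Legendre polynomials. Therefore (15) gives
$$F(t;H)\ll L\big(\sqrt{hL}\,e^{-A/2}+1/T\big)\ll L^2e^{-A/2}.$$
By (14) and $V\ge(\log L)^2$, we get $F(t;H)\le e^{-V}$ for large $T$. ∎
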